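\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\nn}{\mathsf n}

\begin{document}

\title[Kelvin--Voigt damping in Lipschitz domains]{Stabilization for the wave equation with Kelvin--Voigt damping in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation with a bounded measurable Kelvin--Voigt damping in a bounded Lipschitz domain. If the damping is not zero almost everywhere, the energy of regular solutions decays like a negative power of $\ln t$. If the domain is locally star-shaped, the power is the same as in a smooth domain. This last hypothesis cannot be dropped: in dimension $n\ge6$ there are Lipschitz domains in which the power is arbitrarily small, for every compactly supported damping. The proof rests on quasimodes that concentrate at the boundary faster than exponentially. They also give Lipschitz domains in which the Lebeau--Robbiano inequality and the null controllability of the heat equation fail.
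\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A vibrating body loses energy through external friction or through the viscosity of its own material. The Kelvin--Voigt model describes the second mechanism. Its damping operator has the same order as the elastic one, which makes it sensitive to irregular coefficients. A jump destroys exponential stability even for a string \cite{LL}, and for discontinuous coefficients geometric control gives in general only polynomial rates \cite{Burq,BS}. Without geometric control one expects logarithmic decay. We ask how much regularity of the damping and of the domain this decay requires.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain, that is, locally the region above a Lipschitz graph. For $0\le a\in L^\infty(\Omega)$ consider
\begin{equation}\label{wave}
\begin{cases}
\partial_t^2u-\Delta u-\dv(a\nabla\partial_tu)=0&\text{in }\Omega\times(0,\infty),\\
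u=0&\text{on }\partial\Omega\times(0,\infty),\\
(u,\partial_tu)|_{t=0}=(u^0,u^1).
\end{cases}
\end{equation}
The energy $E(u,t)=\frac12\int_\Omega(|\nabla u|^2+|\partial_tu|^2)$ decreases at the rate $\int_\Omega a|\nabla\partial_tu|^2$. The generator $\A$ of \eqref{wave} is defined in Section \ref{s2}.

Ammari, Hassine and Robbiano \cite{AHR} proved that $E(u,t)=O((\ln t)^{-2k})$ for data in $\mathcal D(\A^k)$, when $a=d\,\mathbf 1_\omega$ and both $\Omega$ and $\omega\Subset\Omega$ are smooth; see also \cite{RZ}. Burq \cite{Burq} obtained this rate when $\Omega$ is $C^2$ and $a$ is bounded below on an open set, and showed that it is optimal in an ellipse. For the viscous damping $a\partial_tu$, Burq and Moyano \cite{BM} treated measurable sets in $W^{2,\infty}$ domains.

Following \cite{AEWZ}, call $\Omega$ \emph{locally star-shaped} if each boundary point lies in a ball $B$, centered in $\Omega$, such that $B\cap\Omega$ is star-shaped about the center of $B$. Convex domains, $C^1$ domains and Lipschitz polyhedra have this property.

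\begin{thm}\label{T1}
There is $\alpha\ge1$, depending only on $\Omega$, with the following property. If $a$ is not zero almost everywhere and $k\ge1$, then
\[
E(u,t)\le\frac{C}{(\ln(2+t))^{2k/\alpha}}\|(u^0,u^1)\|^2_{\mathcal D(\A^k)},\qquad t>0,
\]
with $C=C(\Omega,a,k)$. If $\Omega$ is locally star-shaped, one can take $\alpha=1$.
\end{thm}

The proof combines the perturbative argument of \cite{Burq} with spectral inequalities, as in \cite{BM}. One would like to have $\alpha=1$ in every Lipschitz domain. Our main result is that this is false, even for $a=d\,\mathbf 1_\omega$, and that no universal exponent exists.

\begin{thm}\label{T2}
Let $n\ge6$ and $\alpha\ge1$. There is a bounded Lipschitz domain $\Omega\subset\R^n$ such that, for every $0\le a\in L^\infty$ with compact support in $\Omega$ and every $k\ge1$, some datum in $\mathcal D(\A^k)$ satisfies
\[
\limsup_{t\to\infty}\,(\ln t)^{2k/\alpha}E(u,t)=+\infty .
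\]
\end{thm}

This follows from a statement about the Laplacian alone.

\begin{thm}\label{T3}
Let $n\ge6$ and $\alpha\ge1$. There are a bounded Lipschitz domain $\Omega\subset\R^n$, numbers $\lambda_j\to\infty$ and functions $u_j\in H^1_0(\Omega)$ such that
\[
\|u_j\|_{L^2}=1,\qquad\|(\Delta+\lambda_j^2)u_j\|_{H^{-1}}\le e^{-\lambda_j^\alpha},
\]
and $u_j$ vanishes on any given compact subset of $\Omega$ for $j$ large.
\end{thm}

The spectral inequality of Lebeau and Robbiano \cite{LR}, which is \eqref{LR} below with $\alpha=1$, and the null controllability of the heat equation hold in locally star-shaped domains \cite{AEWZ}; see also \cite{BP}. To our knowledge the general Lipschitz case was open.

\begin{cor}\label{C1}
In the domain of Theorem \ref{T3} with $\alpha=3$, the Lebeau--Robbiano inequality fails for every open $\omega\Subset\Omega$. The Dirichlet heat equation is not null controllable from such an $\omega$ in any time.
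\end{cor}

We do not know whether $\alpha=1$ is admissible for all Lipschitz domains when $2\le n\le5$.

Our domain is a thin channel that closes along an edge. A mode oscillating across the channel decays faster where the channel narrows. A mode oscillating in an invariant direction keeps its rate of decay where the channel widens. Alternating the two accelerates the decay. This switching of modes goes back to Pli\'s \cite{Plis} and Miller \cite{Miller}, and is used in \cite{FK,KLP}. In those works the coefficients vary, whereas here only the boundary does. The Lipschitz condition forces the channel to widen in some direction. We let this direction wind around the edge, so that the channel can still narrow repeatedly in the direction of decay. The gluing errors are then removed by a very small displacement of one wall.

Section \ref{s2} gives the functional setting, and Section \ref{s3} the interpolation estimates. Theorem \ref{T1} is proved in Section \ref{s4}. The remaining results are proved in Section \ref{s5}.

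\section{Well-posedness}\label{s2}

Let $\mathcal H=H_0^1(\Omega)\times L^2(\Omega)$, with $\|(u,v)\|^2=\|\nabla u\|_{L^2}^2+\|v\|_{L^2}^2$, and set
\begin{gather*}
\A(u,v)=(v,\Delta u+\dv(a\nabla v)),\\
\mathcal D(\A)=\{(u,v)\in H_0^1\times H^1_0:\ \Delta u+\dv(a\nabla v)\in L^2\}.
\end{gather*}

\begin{prop}\label{wp}
The operator $\A$ is invertible and generates a contraction semigroup on $\mathcal H$.
\end{prop}

\begin{proof}
For $U=(u,v)\in\mathcal D(\A)$,
\begin{equation}\label{diss}
\mathrm{Re}\langle\A U,U\rangle=-\int_\Omega a|\nabla v|^2 .
\end{equation}
The equation $\A U=(f,g)$ means $v=f$ and $\Delta u=g-\dv(a\nabla f)\in H^{-1}$. So $\A$ has a bounded inverse, and the Lumer--Phillips theorem applies.
\end{proof}

A spectral point on $i\R$ lies on the boundary of the spectrum, so it is an approximate eigenvalue. Hence an a priori estimate for $\A-i\lambda$ implies its invertibility.

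\section{Interpolation estimates}\label{s3}

We use the following theorem of Vessella; see \cite[Theorem 4]{AEWZ}.

\begin{lem}\label{ana}
Suppose that $|\partial^\gamma f|\le M|\gamma|!\,(\varkappa r)^{-|\gamma|}$ in $B_{2r}$ for all $\gamma$, and that $K\subset B_r$ has measure at least $\varkappa|B_r|$. Then
\[
\sup_{B_r}|f|\le C\Big(\frac1{|K|}\int_K|f|\Big)^\theta M^{1-\theta},
\]
where $C$ and $\theta\in(0,1)$ depend only on $\varkappa>0$ and the dimension.
\end{lem}

Let $-\Delta e_j=\omega_j^2e_j$ be the normalized Dirichlet eigenfunctions. For $\Lambda\ge1$ let $\mathcal E_\Lambda$ be the span of those with $\omega_j\le\Lambda$.

\begin{prop}\label{spec}
There is $\alpha=\alpha(\Omega)\ge1$, equal to $1$ if $\Omega$ is locally star-shaped, such that for every $K\subset\Omega$ of positive measure
\[
\|\nabla f\|_{L^2(\Omega)}\le Ce^{C\Lambda^\alpha}\|\nabla f\|_{L^2(K)},\qquad f\in\mathcal E_\Lambda .
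\]
\end{prop}

\begin{proof}
We may take $f=\sum c_je_j$ real, with $\|f\|_{L^2}=1$. The function $\sum c_je_j\cosh(\omega_j\sigma)$ is harmonic in $\Omega\times\R$. So $f$ satisfies the derivative bounds of Lemma \ref{ana} whenever $B_{4r}\subset\Omega$ and $c/\Lambda\le r\le1$, with $M=Ce^{C\Lambda}$.

We first show that, for every ball $B\Subset\Omega$,
\begin{equation}\label{LR}
\|f\|_{L^2(\Omega)}\le Ce^{C\Lambda^\alpha}\|f\|_{L^2(B)} .
\end{equation}
For locally star-shaped domains and $\alpha=1$ this is \cite[Theorem 3]{AEWZ}. In general, Hardy's inequality gives $\|f/\mathrm{dist}(\cdot,\partial\Omega)\|_{L^2}\le C\Lambda$. Hence $|f(x)|\ge c$ at some point $x$ at distance at least $c/\Lambda$ from the boundary. By the cone condition, $x$ is joined to a fixed interior ball by $L\le C_\Omega(1+\ln\Lambda)$ balls as above, with consecutive ones overlapping in a fixed proportion. A bounded number of further balls reaches $B$. Applying Lemma \ref{ana} along the chain gives
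\[
c/M\le C\big(\|f\|_{L^2(B)}/M\big)^{c_B\theta^L}.
\]
This is \eqref{LR} with $\alpha=1+C_\Omega\ln(1/\theta)$.

Now choose a small ball $B$ with $4B\subset\Omega$ and $|K\cap B|>0$. Interpolation and Lemma \ref{ana}, applied to $\nabla f$, give
\[
\|\Delta f\|_{L^2(B)}\le C\|\nabla f\|_{L^2(B)}^{1/2}\|\nabla f\|_{H^2(B)}^{1/2}\le Ce^{C\Lambda}\|\nabla f\|_{L^2(K)}^{\theta/2}.
\]
Apply \eqref{LR} to $\Delta f\in\mathcal E_\Lambda$, whose norm is at least $\omega_1^2$. We get $\|\nabla f\|_{L^2(K)}\ge ce^{-C\Lambda^\alpha}$, while $\|\nabla f\|_{L^2(\Omega)}\le\Lambda$.
\end{proof}

The next lemma adds a potential to the three-ball inequality for star-shaped domains \cite{KN,AEWZ}.

\begin{lem}\label{three}
Let $\mathcal O\subset B_6\subset\R^d$ be a Lipschitz domain, star-shaped about $0$. Let $q\in H^1(\mathcal O)$ be real, vanish on $\partial\mathcal O\cap B_6$ and solve $\Delta q=Vq$. Assume that $V\in C^1(B_6)$ and $|V|+|\nabla V|\le\tau^2$, where $\tau\ge1$. Extend $q$ by zero. Then for $0<r<1$
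\[
\|q\|_{L^2(B_4)}\le Ce^{C\tau}\|q\|_{L^2(B_r)}^\theta\|q\|_{L^2(B_6)}^{1-\theta},
\]
where $C$ and $\theta\in(0,1)$ depend only on $r$ and $d$.
\end{lem}

\begin{proof}
The function $f=qe^{3\tau\sigma}$ solves $\Delta f=Wf$ in $\mathcal O\times\R$, where $W=V+9\tau^2$. In the ball $B_6$ of $\R^{d+1}$ we have $W\ge0$ and $2W+Y\cdot\nabla W\ge0$. Put
\[
H(t)=\int_{\partial B_t}f^2,\qquad I(t)=\int_{B_t}(|\nabla f|^2+Wf^2)=\int_{\partial B_t}f\,\partial_tf ,
\]
where $\partial_t$ is the radial derivative. The function $f$ minimizes $I(6)$ among functions with the same boundary values that vanish outside $\mathcal O\times\R$. By star-shapedness, $f(Y+\varsigma\chi(|Y|)Y)$ is a competitor if $0\le\chi\in C_c^\infty([0,6))$ and $\varsigma\ge0$ is small. Differentiate at $\varsigma=0$ and let $\chi\to\mathbf 1_{[0,t]}$. For almost every $t$ this gives
\[
tI'\ge(d-1)I+2t\int_{\partial B_t}(\partial_tf)^2+\int_{B_t}(2W+Y\cdot\nabla W)f^2 .
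\]
Since $H'=dH/t+2I$, the Cauchy--Schwarz inequality shows that $tI/H$ is nondecreasing. So $\ln H$ is convex in $\ln t$, and by H\"older's inequality so is $\ln\int_{B_t}f^2$. Use this with the radii $r,5,6$.
\end{proof}

\section{Stabilization result}\label{s4}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $c>0$ such that $K=\{a\ge c\}$ has positive measure. We claim that
\begin{equation}\label{res}
\|(\A-i\lambda)^{-1}\|\le Ce^{C|\lambda|^\alpha},\qquad\lambda\in\R .
\end{equation}
By Proposition \ref{wp} we may keep $\lambda$ away from $0$. Let $U=(u,v)$ and $(\A-i\lambda)U=F=(f,g)$. Then
\[
v=i\lambda u+f,\qquad(\Delta+\lambda^2)u=g+i\lambda f-\dv(a\nabla v).
\]
By \eqref{diss}, $\int a|\nabla v|^2\le\|F\|\|U\|$. Therefore
\[
\|(\Delta+\lambda^2)u\|_{H^{-1}}+\|\nabla u\|_{L^2(K)}\le C(1+|\lambda|)\big(\|F\|+\|F\|^{1/2}\|U\|^{1/2}\big).
\]
Let $u'$ be the projection of $u$ on $\mathcal E_{1+2|\lambda|}$. Expansion in eigenfunctions gives $\|\nabla(u-u')\|_{L^2}\le C\|(\Delta+\lambda^2)u\|_{H^{-1}}$. Applying Proposition \ref{spec} to $u'$, we obtain
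\[
\|U\|\le Ce^{C|\lambda|^\alpha}\big(\|F\|+\|F\|^{1/2}\|U\|^{1/2}\big).
\]
This proves \eqref{res}. By \cite[Theorem 1.5]{BD}, a bounded semigroup satisfying \eqref{res} obeys $\|e^{t\A}\A^{-k}\|\le C(\ln(2+t))^{-k/\alpha}$.
\end{proof}

\section{Lack of a universal rate}\label{s5}

Fix $\alpha\ge1$ and put $\beta=4\alpha$.

\subsection{The channel}

Choose a smooth $\phi_0>0$ on $(0,\infty)$ with
\[
\phi_0'>0,\qquad\phi_0(2x)=2^{\beta+1}\phi_0(x),\qquad\phi_0''<0\ \text{ on }[1,2]\setminus(1.3,1.7).
\]
To do so, let $\ln\phi_0'$ gain $\beta\ln2$ over each dyadic interval and integrate from $0$. Put $\kappa=\phi_0''/\phi_0'$ and $A_0=1+\max_{[1,2]}\kappa$.

Let $S,T$ be smooth and $2\pi$-periodic, with $S(\xi)=-\xi$ on $[-1,1]$ and $T''=-A_0$ outside $(-\frac12,\frac12)+2\pi\mathbb Z$. Take cutoffs with values in $[0,1]$:
\begin{itemize}
\item $\chi\in C_c^\infty(1.15,1.85)$, equal to $1$ on $[1.2,1.8]$;
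\item $\tilde\chi\in C_c^\infty(1.25,1.75)$, equal to $1$ on $[1.3,1.7]$.
\end{itemize}
For $A>1$, $1/p\in\mathbb N$, $(x,z)\in[1,2]\times\R$ and $\xi=(x-z)/p$, define
\begin{gather*}
w=x+Ap\chi(x)S(\xi),\qquad\tilde w=x+\tfrac{A-1}{2A-1}\,p\chi(x)S(\xi),\\
\phi=\phi_0(x)+p^2\tilde\chi(x)\phi_0'(x)T(\xi).
\end{gather*}
The \emph{strips} are the components of $\{1.2\le x\le1.8,\ \mathrm{dist}(\xi,2\pi\mathbb Z)\le1\}$. Their \emph{cores} are given by $1.25\le x\le1.75$ and $\mathrm{dist}(\xi,2\pi\mathbb Z)\le\frac12$.

Let $\partial_\nn$ be the derivative in the direction $\nn=\nabla\phi/|\nabla\phi|=(1,0)+O(p)$. Then
\[
\partial_\nn\ln|\nabla\phi|=\kappa+\tilde\chi T''+O(p),
\]
and on the strips $\partial_\nn\ln w=(1-A)/x+O(p)$. Fixing $A$ large and then $p$ small, we obtain the following properties.
\begin{itemize}
\item[(a)] The functions $w/x$, $\tilde w/x$, $(\partial_x+\partial_z)w$ and $(\partial_x+\partial_z)\tilde w$ take values in $(0.9,1.1)$.
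\item[(b)] On each strip, $w$ and $\tilde w$ are affine with orthogonal gradients.
\item[(c)] $\partial_\nn\ln|\nabla\phi|\le-c$ outside the cores, and $\partial_\nn\ln(w|\nabla\phi|)\le-c$ in the cores.
\end{itemize}

We transplant these functions to the unit disc. For $X\in\R^2$ put $\rho=1-|X|$. Let $m$ be a large power of $16$, and set
\[
\rho_0=m^{-1/2},\qquad\rho_1=m^{-1/4}.
\]
On each dyadic shell $r\le\rho\le2r$ contained in $\{\rho_0\le\rho\le4\rho_1\}$, use the coordinates $(x,z)=(\rho,\arg X)/r$. Near each strip they differ from Cartesian coordinates for $X/r$ by $O(r)$ in every $C^k$ norm. Using cutoffs with disjoint supports in $\{1.1<x<1.9\}$, modify them by $O(r)$ so that they are Cartesian on every strip.

From now on, $w,\tilde w,\phi$ denote the functions $rw,\ r\tilde w,\ r^{\beta+1}\phi$ of $X$ on these shells. Elsewhere we put $w=\tilde w=\rho$ and $\phi=\phi_0(\rho)$. The pieces fit together smoothly. For $m$ large, (a)--(c) still hold in the variable $X/r$.

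Let $g(\rho)$ be continuous, equal to $\rho$ outside $(\rho_0,8\rho_1)$, equal to $\rho_0$ on $[\rho_0,4\rho_1]$, and affine on $[4\rho_1,8\rho_1]$. Thus $0\le g'\le2$. For small $\eps>0$ and $\mathbb T=\R/2\pi\mathbb Z$, set
\[
G=\{(X,R,y,s):\ |X|<1,\ \ 1-4\eps\tilde w<R<1-\eps g,\ \ 0<y<\eps w,\ \ s\in\mathbb T\}.
\]
The \emph{walls} are the four graphs bounding $G$. A point lies \emph{above} $D\subset\R^2$ if $X\in D$. Given $h(X,R,s)$, let $G_h$ be the set obtained by replacing $0<y$ with $h<y$. Finally, put
\[
P=-\Delta+V,\qquad V=(m^2-\tfrac14)R^{-2}-\lambda^2 .
\]
This is $-\Delta-\lambda^2$ acting on $R^{-1/2}e^{im\arg\zeta}u$, where $\zeta\in\mathbb C$ and $R=|\zeta|$.

\begin{prop}\label{one}
There is $\eps>0$ such that, for all large $m$, one can find $\lambda=m(1+o(1))$, $h$ and $u$ with these properties. The function $h$ is even in $s$ and supported in $\{m^{-2}/2\le\rho\le2\rho_1\}$, and $\|h\|_{C^1}=o(1)$. The function $u\in H_0^1(G_h)$ is odd in $s$, nonzero and supported in $\{\rho\le\rho_1\}$, and
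\[
\|Pu\|_{L^2}\le\exp(-m^{\alpha+1/4})\|u\|_{L^2}.
\]
\end{prop}

The proof occupies the next three subsections. The constants $c,C,\theta,\eta$ are independent of $\eps$ and $m$, and $o(\cdot)$ refers to $m\to\infty$ with $\eps$ fixed.

\subsection{The frequency and the cell estimates}

Let $R_0=1-\eps\rho_0$, and define $\mu>0$ and $N$ by
\[
\mu^2=(m^2-\tfrac14)(R_0^{-2}-1)\sim2\eps m^{3/2},\qquad N=\mu\rho_0\max(1,\rho/\rho_0)^{\beta+1}.
\]
Then $N\ge\mu\rho_0\ge\sqrt\eps\,m^{1/4}$. We write
\[
f_1\lesssim f_2\quad\text{if}\quad f_1\le e^{C\eps N}f_2\ \text{ for }m\ge m(\eps),
\]
with $N$ taken at the place considered. This notation absorbs all fixed powers of $m$.

Consider the rotation-invariant domain in $(X,R,y)$ given by the inequalities defining $G$, with $w=\tilde w=\rho$ and $\rho<2\rho_0$. It coincides with the section of $G$ for $\rho\le1.1\rho_0$. Let $\Lambda_0$ be the first Dirichlet eigenvalue of $-\Delta+(m^2-\frac14)R^{-2}$ in this domain. Its eigenfunction $b_0>0$ is radial in $X$.

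Testing on a ball of radius $c\eps m^{-2/3}$ at $\rho=m^{-2/3}$ gives
\[
0\le\Lambda_0-(m^2-\tfrac14)\le C_\eps m^{4/3}=o(\mu^2).
\]
We choose $k_0=\lfloor\mu\rfloor$ and $\lambda^2=\Lambda_0+k_0^2$. Then $P(b_0\sin k_0s)=0$, and
\begin{equation}\label{V}
V(R_0)=o(\mu^2),\qquad(\eps\rho)^2|V(R)|\le C(\eps N)^2\quad(R\in\mathbb C,\ |R-1|\le20\eps\rho).
\end{equation}

Let $m^{-2}\le\rho(X_0)<4\rho_1$ and $\ell=\eps\rho(X_0)$. Let $Y_0$ be the center of the rectangle cut out of $G$ by $(X,s)=(X_0,s_0)$. We call the family $Q_j=G\cap B(Y_0,j\ell)$ a \emph{cell}. Let $\Sigma_Q$ be the closed cube of side $\ell/10$ in the wall $\{y=0\}$, centered below $Y_0$.

The sides of the rectangle lie in $[2.6\ell,4.4\ell]$ and $[0.9\ell,1.1\ell]$, and the walls have slopes $O(\eps)$. So for small $\eps$, $Q_6$ is star-shaped about $Y_0$, and $Q_3$ contains all points of $G$ with $|(X,s)-(X_0,s_0)|\le\ell$.

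\begin{lem}\label{cell}
{\rm(i)} Let $q\in H^1(Q_6)$ be real, solve $Pq=0$ and vanish on the walls. If $K\subset\Sigma_Q$ and $|K|\ge\frac12|\Sigma_Q|$, then
\[
\|\partial_yq\|_{C^1(2\Sigma_Q)}\lesssim\|q\|_{L^2(Q_6)},\qquad
\|q\|_{H^1(Q_3)}\lesssim\|\partial_yq\|_{L^2(K)}^\theta\|q\|_{L^2(Q_6)}^{1-\theta}.
\]

{\rm(ii)} Let $b>0$ solve $(P+W)b=0$ in $Q_6$ and vanish on the walls, where $\ell^2|W|\le C(\eps N)^2$. Then
\[
\sup_{Q_3}b\lesssim b(Y_0),\qquad\sup_{Q_3}b\lesssim\inf_{\Sigma_Q}\partial_yb,\qquad|\nabla\ln b(Y_0)|\le CN/\rho .
\]
For a positive solution in the variables $(X,R,s)$ alone, vanishing on the two walls in $R$, one has likewise $\sup_{Q_3}b\lesssim\inf_{\Sigma_Q}b$.
\end{lem}

\begin{proof}
Dilate by $1/\ell$. By \eqref{V}, the new $V$ is holomorphic and bounded by $\tau^2$, where $\tau=C\eps N$.

(i) Reflect $q$ oddly across $y=0$. The function $q\,e^{2\tau\sigma_1}\cos(2\tau\sigma_2)$ is annihilated by
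\[
\Delta+\big(1-V/4\tau^2\big)\partial_{\sigma_1}^2+\partial_{\sigma_2}^2 .
\]
This operator is in divergence form and uniformly elliptic, with uniformly analytic coefficients. Interior analyticity gives the first estimate. It also allows us to apply Lemma \ref{ana} to $\partial_yq|_{y=0}$, with $M=Ce^{C\tau}\|q\|_{L^2(Q_6)}$. This propagates smallness from $K$ to $\Sigma_Q$.

For uniformly elliptic equations with Lipschitz coefficients, the $L^2$ norm on an interior ball is at most $C\delta^\theta M^{1-\theta}$. Here $\delta$ bounds the Cauchy data on a flat boundary piece, and $M\ge\delta$ bounds the global $L^2$ norm \cite[Theorem 1.7]{ARRV}. This propagates smallness from $\Sigma_Q$ to a fixed ball around $Y_0$. Lemma \ref{three} and Caccioppoli's inequality finish the proof.

(ii) On balls of radius $c/\tau$ the rescaled potential is bounded. So the gradient estimate, Harnack's inequality and Hopf's lemma on the flat wall hold with uniform constants. So does Carleson's estimate \cite{CFMS}, which bounds $b$ near a boundary point by its value at an interior point at distance comparable to $1/\tau$ from the walls. Any two such interior points are joined by $O(\tau)$ of these balls, which costs a factor $e^{C\tau}$.
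\end{proof}

\subsection{An approximate solution}

Define $\gamma$ by $\gamma\max_{[\rho_0,2\rho_0]}\phi_0'=\mu/4$. For $\rho\ge\rho_0$, the quantities $\gamma\phi$, $\gamma\rho|\nabla\phi|$ and $N$ are comparable. We first construct exact local solutions that touch $e^{-\gamma\phi}$ from below.

\begin{lem}\label{loc}
There is a small $d_0>0$, independent of $\eps$ and $m$, with the following property. Let $1.02\rho_0\le\rho(X_*)\le3\rho_1$, and let $D$ be the disc of center $X_*$ and radius $d_0\rho(X_*)$. There are an integer $1\le k\le m^C$ and a function $b(X,R,y)$ vanishing on the walls, such that above $D$ we have $P(b\sin ks)=0$ and
\[
|b|\lesssim e^{-\gamma\phi-cN|X-X_*|^2/\rho^2}.
\]
Moreover, on every $\Sigma_Q$ above $D$,
\[
\partial_yb\gtrsim e^{-\gamma\phi-CN|X-X_*|^2/\rho^2}.
\]
\end{lem}

\begin{proof}
Let $r$ be the size of the shell containing $X_*$. Dilate by $1/r$, and return to the normalization of $w$ and $\phi$ used in (a)--(c). The exponent $\gamma\phi$ becomes $\nu\phi$, where $\nu=\gamma r^{\beta+1}$ is comparable to $N$. Put
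\[
\mathsf U=\begin{cases}|\nabla\phi(X_*)|^2&\text{if $X_*$ is outside the cores},\\
|\nabla\phi(X_*)|^2\,w(X_*)^2/w^2&\text{if $X_*$ is in a core.}\end{cases}
\]
By (c), at $X_*$ we have $\mathsf U=|\nabla\phi|^2$ and $\partial_\nn(\mathsf U-|\nabla\phi|^2)\ge c$.

Solve $|\nabla\Phi|^2=\mathsf U$ by characteristics, with $\partial_\nn\Phi>0$ and with $\Phi=\phi+C_1|X-X_*|^2$ on the line through $X_*$ orthogonal to $\nn$. Then $\Phi-\phi$ vanishes to second order at $X_*$. Differentiating the equation shows that the $\nn\nn$ entry of its Hessian is at least $c$, and that the mixed entry is bounded independently of $C_1$. The remaining entry is $2C_1$. So for $C_1$ large and then $d_0$ small,
\begin{equation}\label{touch}
c|X-X_*|^2\le\Phi-\phi\le C|X-X_*|^2\quad\text{on }2D,
\end{equation}
and the derivatives of $\Phi$ are uniformly bounded. We also arrange that $2D$ lies in $\{\rho_0<\rho<4\rho_1\}$, and in a strip if $X_*$ is in a core.

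Above $2D$ the outer wall is $R=R_0/r$. By \eqref{V}, the dilated potential satisfies $V\ge-o(\nu^2)$ there. Within distance $\nu^{-1/2}$ of that wall it also satisfies $V\le o(\nu^2)$, because $m^2r^3\le C\nu^2/\eps$. Let $f(t)=\sin(\pi\sqrt\nu\,t)$ on $[0,\nu^{-1/2}]$, and $f=0$ elsewhere.

\emph{Outside the cores.} Take $k=\lfloor\nu\sqrt{\mathsf U}/r\rfloor$. We must solve $(-\Delta+V+W)b=0$ with $W=r^2k^2=\nu^2\mathsf U(1+o(1))$. Set
\[
\overline b=e^{-(1-\eps)\nu\Phi},\qquad\underline b=e^{-(1+\eps)\nu\Phi}f(R_0/r-R)f(y).
\]
We have $\Delta e^{-\nu'\Phi}=(\nu'^2\mathsf U+O(\nu'))e^{-\nu'\Phi}$ and $f''\ge-\pi^2\nu f$ on $(0,\infty)$ in the sense of distributions. So for large $m$, $\overline b$ is a supersolution and $\underline b\le\overline b$ is a subsolution.

As $V+W>0$, the Dirichlet problem above $2D$ with boundary values $\underline b$ has a solution $b$, and $\underline b\le b\le\overline b$. The upper bound follows from \eqref{touch}. The lower bound follows from \eqref{touch} and Lemma \ref{cell}(ii).

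\emph{In a core.} Here $w$ is affine. The walls $y=0$ and $y=\eps w$ form a wedge of angle $\vartheta_0=\arctan(\eps|\nabla w|)$. Let $(\varrho,\vartheta)$ be polar coordinates around its edge, so that $\varrho=w/|\nabla w|$ on $y=0$. By (b), the other two walls are invariant under rotation in $\vartheta$, and so is $V$. Take $k=1$ and
\[
b=\varrho^{-1/2}\sin(J\vartheta)\,b',\qquad J\in(\pi/\vartheta_0)\mathbb N,
\]
with $b'$ independent of $\vartheta$. The equation becomes one on the wall $y=0$:
\[
(-\Delta_{X,R}+V+W)b'=0,\qquad W=(J^2-\tfrac14)\varrho^{-2}+r^2 .
\]
Since $\varrho^2\mathsf U$ is constant, we can choose $J$ so that $W=\nu^2\mathsf U(1+o(1))$. Construct $b'$ as before, omitting the factor $f(y)$. The rotation moves $X$ by $O(\eps^2)$, and $\partial_yb=J\varrho^{-3/2}b'$ on $y=0$. Both bounds follow.
\end{proof}

Next we match these solutions with $b_0$. Let $\mathsf b(\rho)$ be the value of $b_0$ at the center of the rectangle, and normalize $b_0$ so that $\mathsf b=e^{-\gamma\phi}$ at $\rho=1.02\rho_0$. Define the continuous weight
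\[
\psi=\begin{cases}-\gamma\phi,&\rho\ge1.02\rho_0,\\ \ln\mathsf b(\max(\rho,m^{-2})),&\rho\le1.02\rho_0.\end{cases}
\]
By Lemma \ref{cell}(ii), $|\nabla\psi|\le CN/\rho$. So $\psi$ and $N$ oscillate by at most $C\eps N$ on each $Q_{12}$.

For $\rho\ge\rho_0$ we have $V+k_0^2\ge\mu^2/2$, so $e^{-\mu\rho/2}$ is a supersolution of the equation for $b_0$. By the maximum principle, $e^{\mu\rho/2}$ times the maximum of $b_0$ at level $\rho$ is nonincreasing on $[\rho_0,2\rho_0)$. Since $\gamma\phi_0'\le\mu/4$, Lemma \ref{cell}(ii) gives
\begin{equation}\label{match}
\begin{aligned}
e^{-\gamma\phi}&\lesssim e^\psi&&\text{for }\rho_0\le\rho\le1.02\rho_0,\\
b_0&\lesssim e^{\psi-\mu(\rho-1.02\rho_0)/4}&&\text{for }1.02\rho_0\le\rho\le1.09\rho_0.
\end{aligned}
\end{equation}

Let $\chi_0(\rho)\ge0$ equal $1$ for $\rho\le1.05\rho_0$ and $0$ for $\rho\ge1.08\rho_0$. To each disc $D$ attach a cutoff $\chi_D\ge0$, equal to $1$ on $\frac14D$ and supported in $\frac12D$. By Lemma \ref{loc} and \eqref{match}, there is $\eta>0$ such that each solution is $\lesssim e^{\psi-10\eta N}$ near the support of the gradient of its cutoff.

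Choose centers $X_i$, $i\ge1$, forming a maximal family in $\{1.02\rho_0\le\rho\le3\rho_1\}$ with mutual distances at least $d_1\rho$. Here $d_1\ll d_0$ is fixed so small that the loss $C|X-X_i|^2/\rho^2$ in Lemma \ref{loc} is at most $\eta$ within distance $3d_1\rho$ of $X_i$. The discs have bounded overlap. With the corresponding cutoffs and solutions, put
\[
U=\sum_{i\ge0}\chi_i\,b_i\sin(k_is),\qquad G_j=G\cap\{\rho<j\rho_1\}.
\]
The function $U$ is odd in $s$, vanishes on the walls, and satisfies $|U|\lesssim e^\psi$ on each $Q_3$. By interior estimates and odd reflection, its derivatives of order at most two obey the same bound for $(X,R,s)\in2\Sigma_Q$ and $0\le y\le\eps\rho/2$. Only derivatives of the cutoffs contribute to $PU$. So by Caccioppoli's inequality, for small $\eps$,
\begin{equation}\label{err}
\|e^{-\psi+9\eta N}PU\|_{L^2(G_1)}\le1 .
\end{equation}

We claim that each cell with $\rho(X_0)\le\rho_1$ has a set $K\subset\Sigma_Q$ such that
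\begin{equation}\label{flux}
|K|\ge\tfrac12|\Sigma_Q|,\qquad|\partial_yU|\gtrsim e^{\psi-\eta N}\ \text{ on }K .
\end{equation}
Indeed, fix $(X,R)$. Then $\partial_yU|_{y=0}$ is a sum of boundedly many terms $c_i\sin(k_is)$. All the $c_i$ are nonnegative, and one of them is $\gtrsim e^{\psi-\eta N}$. The Tur\'an--Nazarov inequality \cite{Naz} states that a trigonometric polynomial $\mathsf p$ with $M$ terms satisfies
\[
\sum_j|\hat{\mathsf p}(j)|\le(C/|I|)^{M-1}\sup_I|\mathsf p|
\]
for every $I\subset\mathbb T$ of positive measure. Hence, for $C'$ large, the set of $s$ where $|\partial_yU|\le m^{-C'}\max c_i$ has measure less than $\ell/20$. This proves \eqref{flux}.

\subsection{Correction by moving a wall}

Let $\Sigma$ be the union of the cubes $2\Sigma_Q$ over the cells with $m^{-2}\le\rho(X_0)\le\rho_1$. Let $\mathcal X$ be the space of real pairs $(v,h)$, with $v\in H_0^1(G_2)$ and $h\in C^1$ supported in $\Sigma$, normed by
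\[
\|(v,h)\|_{\mathcal X}=\|e^{-\psi+5\eta N}v\|_{H^1}+\sup e^{5\eta N}(|h|+|\nabla h|).
\]
Let $\mathcal Y=H^{-1}(G_1)$, with the norm dual to $\|e^{\psi-8\eta N}q\|_{H^1}$.

Fix $\hat\chi\in C_c^\infty(-\frac12,\frac12)$ with $\hat\chi(0)=1$. Put $Z=\hat\chi(y/\eps\rho)\,h$ and
\[
\mathcal L(v,h)=Pv-P(Z\partial_yU),\qquad\text{where}\quad\langle Pf,q\rangle=\int(\nabla f\cdot\nabla q+Vfq).
\]

\begin{lem}\label{onto}
For $\eps$ small and $m$ large, every $F\in\mathcal Y$ has a preimage under $\mathcal L$ of norm at most $2\|F\|_{\mathcal Y}$.
\end{lem}

\begin{proof}
By the closed range theorem it suffices to show that $\|\mathcal L^*q\|\ge\|q\|$ for all $q$. Suppose on the contrary that some $q\in H_0^1(G_1)$, extended by zero, satisfies
\begin{equation}\label{dual}
\|e^{\psi-8\eta N}q\|_{H^1}=1,\qquad|\langle\mathcal L(v,h),q\rangle|\le\|(v,h)\|_{\mathcal X}\ \text{ for all }(v,h).
\end{equation}
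Fix a cell with $\rho(X_0)\le\rho_1$. Taking $h=0$ gives $\|Pq\|_{H^{-1}(Q_{12})}\lesssim e^{-\psi+5\eta N}$.

For $L\in[7\ell,8\ell]$, the set $\mathcal B=G\cap\{|X-X_0|<7\ell,\ |s-s_0|<L\}$ lies between $Q_6$ and $Q_{12}$. The Dirichlet eigenvalues of $P$ in $\mathcal B$ have the form $E_i+(\pi j/2L)^2$, with $E_i$ independent of $L$. At most $m^C$ of these branches meet $[-1,1]$, and each has derivative at most $-1$ in $L$. So we can choose $L$ such that the spectrum is at distance at least $m^{-C'}$ from $0$. Solving $Pq_2=Pq$ with $q_2\in H^1_0(\mathcal B)$, we get
\[
q=q_1+q_2,\quad Pq_1=0,\quad\|q_2\|_{H^1}\lesssim e^{-\psi+5\eta N},\quad\|q_1\|_{H^1}\lesssim e^{-\psi+8\eta N}.
\]

Let $\chi_Q$ equal $1$ on $\Sigma_Q$ and be supported in $2\Sigma_Q$. Take $h=\chi_Q^2\,\partial_yU\,\partial_yq_1|_{y=0}$. By Lemma \ref{cell}(i), $\|h\|_{C^1}\lesssim e^{8\eta N}$. The pairing of $P(Z\partial_yU)$ with $q$ is therefore $\lesssim e^{13\eta N}$ in modulus, by \eqref{dual}. Its pairing with $q_2$ obeys the same bound, by the estimate on $q_2$. Green's formula for $q_1$ then gives
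\[
\int_{y=0}\chi_Q^2|\partial_yU|^2|\partial_yq_1|^2=-\langle P(Z\partial_yU),q_1\rangle\lesssim e^{13\eta N}.
\]
By \eqref{flux}, $\|\partial_yq_1\|_{L^2(K)}\lesssim e^{-\psi+7.5\eta N}$. Lemma \ref{cell}(i) now yields
\[
\|e^{\psi-8\eta N}q\|_{H^1(Q_3)}\le e^{C\eps N-\theta\eta N/2}\le e^{-\theta\eta\mu\rho_0/4},
\]
provided $\eps$ is small compared with $\theta\eta$.

It remains to treat $\rho\le m^{-2}$. Let $\chi_*(\rho)$ equal $1$ there and vanish for $\rho\ge(1+\eps)m^{-2}$. On its support the channel has thickness at most $m^{-2}$, and $|V|\le m^2$. So $P$ is coercive there, by Poincar\'e's inequality, and
\[
\|\chi_*q\|_{H^1}\le m^C\big(\|Pq\|_{H^{-1}(\rho<(1+\eps)m^{-2})}+\|q\|_{H^1(\mathrm{supp}\,\nabla\chi_*)}\big).
\]
The first term is $\lesssim e^{-\psi+5\eta N}$ by \eqref{dual}. The second is controlled by the cells.

At most $m^C$ sets $Q_3$ cover the rest of $G_1$. Summing gives $1\le m^Ce^{-c\mu\rho_0}$, which is false for large $m$.
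\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
If $\|(v,h)\|_{\mathcal X}\le1$, then $|Z|+|\nabla Z|\lesssim e^{-5\eta N}$. So $Y\mapsto Y+Z(Y)e_y$ is a diffeomorphism from $G$ onto $G_h$. Since $V$ does not depend on $y$, it transforms $P$ into the operator
\begin{gather*}
\langle P_hf,q\rangle=\int_G(1+\partial_yZ)(\nabla_Zf\cdot\nabla_Zq+Vfq),\\
\nabla_Z=\nabla-(1+\partial_yZ)^{-1}(\nabla Z)\,\partial_y .
\end{gather*}
Let $P_h'$ be its part linear in $h$. Integration by parts gives
\[
P_h'U=-P(Z\partial_yU)+\partial_y(Z\,PU).
\]
Thus the equation $P_h(U+v)=0$ in $G_1$ reads $\mathcal L(v,h)=\mathcal N(v,h)$, where
\[
\mathcal N(v,h)=-PU-\partial_y(Z\,PU)-(P_h-P)v-(P_h-P-P_h')U .
\]

By \eqref{err}, $\|\mathcal N(0)\|_{\mathcal Y}=o(1)$. Consider the last three terms on the unit ball of $\mathcal X$. On each cell, their $H^{-1}$ norms and their Lipschitz constants are $\lesssim e^{\psi-10\eta N}$. The norm of $\mathcal Y$ has weight $e^{-\psi+8\eta N}$. So for small $\eps$, the map $\mathcal N$ has Lipschitz constant $o(1)$ on that ball.

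Starting from $\mathsf x_0=0$, use Lemma \ref{onto} to solve
\[
\mathcal L\mathsf x_1=\mathcal N(0),\qquad\mathcal L(\mathsf x_{j+1}-\mathsf x_j)=\mathcal N(\mathsf x_j)-\mathcal N(\mathsf x_{j-1}).
\]
The right sides are odd in $s$, so at each step we may replace $v$ by its odd part and $h$ by its even part. The sequence converges geometrically to a solution $(v,h)$ in the unit ball. In particular $\|h\|_{C^1}=o(1)$.

Transport $U+v$ to $G_h$, and multiply it by a cutoff equal to $1$ for $\rho\le\rho_1/2$ and to $0$ for $\rho\ge\rho_1$. Call the result $u$. On the support of $Pu$ we have $\psi\le-cN$. So for small $\eps$,
\[
\|Pu\|_{L^2}\le e^{-cN(\rho_1)},\qquad N(\rho_1)\ge\sqrt\eps\,m^{(\beta+2)/4}=\sqrt\eps\,m^{\alpha+1/2}.
\]
Near $\rho=\rho_0/2$ we have $U=b_0\sin k_0s$ and $\psi\ge-C\mu\rho_0$. There the $L^2$ norm of $U$ is $\gtrsim e^\psi$ by Harnack's inequality, and that of $v$ is $\lesssim e^{\psi-5\eta N}$. Hence $\|u\|_{L^2}\ge e^{-C\mu\rho_0}\ge e^{-Cm^{1/4}}$, which completes the proof.
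\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T3}]
First let $n=6$. For the functions $w,\tilde w,g,h$ of Proposition \ref{one}, consider
\[
\Omega=\{(X,\zeta,y,s)\in\R^2\times\mathbb C\times\R\times(0,\pi):\ (X,|\zeta|,y,s)\in G_h\}.
\]
The function $R^{-1/2}e^{im\arg\zeta}u$ belongs to $H_0^1(\Omega)$. It is a quasimode with relative error at most $\exp(-m^{\alpha+1/4})$.

Poincar\'e's inequality in $y$ gives $u/\rho\in L^2$. So we can cut the quasimode off to make it vanish for $\rho\le r(m)$, where $0<r(m)<m^{-2}/2$, while changing it arbitrarily little in $H^1$. After normalization, its error in $H^{-1}$ is at most $e^{-2\lambda^\alpha}$ for large $m$.

Choose $m_j\to\infty$ with $8m_{j+1}^{-1/4}<r(m_j)$. Outside the shell $r(m_j)<\rho<8m_j^{-1/4}$, the $j$th construction has $w=\tilde w=g=\rho$ and $h=0$. These shells are disjoint. We can therefore perform all the constructions in a single bounded connected open set $\Omega$. It carries all the quasimodes, and their supports approach the boundary.

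It remains to check that $\Omega$ is Lipschitz. It is the set where the five Lipschitz functions
\[
R-1+4\eps\tilde w,\qquad1-\eps g-R,\qquad y-h,\qquad\eps w-y,\qquad s(\pi-s)
\]
are positive. For $X\ne0$, consider the smooth vector fields
\[
\partial_\rho+\partial_{\arg X}-3\eps\,\partial_R+\tfrac\eps2\,\partial_y\pm\partial_s .
\]
We have (a) and $0\le g'\le2$, and $|\nabla h|$ is as small as we wish if $m_1$ is large. So the first four functions have derivative at least $\eps/4$ along these fields, almost everywhere. The sign takes care of the fifth when $s\in\{0,\pi\}$.

Freeze the field at a boundary point. Near that point, the minimum of the five functions increases at a uniform rate in a fixed direction. Its zero set is therefore a Lipschitz graph. At $X=0$ opposite walls do not meet, and a direction $\pm\partial_R\pm\partial_y\pm\partial_s$ serves the same purpose.

For $n>6$, take the product of $\Omega$ with a cube, and multiply the quasimodes by the first eigenfunction of the cube. This adds a constant to $\lambda_j^2$.
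\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Theorem \ref{T3} with exponent $\alpha+2$, and drop the index $j$. For $j$ large, $a\nabla u=0$. By the Lax--Milgram theorem there is $f\in H_0^1$ with
\[
\Delta f+i\lambda\,\dv(a\nabla f)=(\Delta+\lambda^2)u,\qquad\|f\|_{H^1}\le Ce^{-\lambda^{\alpha+2}}.
\]
Then $W=(u-f,i\lambda(u-f))\in\mathcal D(\A)$ and $(\A-i\lambda)W=(0,-\lambda^2f)$. Normalize $W$ in $\mathcal H$, so that $\|(\A-i\lambda)W\|\le\delta:=e^{-\lambda^{\alpha+1}}$. It follows that
\[
\|e^{t\A}W-e^{i\lambda t}W\|\le t\delta,\qquad\|\A^{-k}W-(i\lambda)^{-k}W\|\le C\delta .
\]
At $t=1/(2\delta)$ we obtain
\[
\|e^{t\A}\A^{-k}\|\ge\tfrac14\lambda^{-k}\ge c(\ln t)^{-k/(\alpha+1)}.
\]
Thus $(\ln t)^{k/\alpha}\|e^{t\A}\A^{-k}\|$ is unbounded as $t\to\infty$. The uniform boundedness principle provides the datum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
For large $j$, $u_j$ vanishes on $\omega$ and lies within $Ce^{-\lambda_j^3}$ of its projection on $\mathcal E_{2\lambda_j}$. So \eqref{LR} fails with $\alpha=1$.

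The energy estimate for the heat equation gives $\|e^{t\Delta}u_j-e^{-\lambda_j^2t}u_j\|_{L^2}\le C_Te^{-\lambda_j^3}$ for $t\le T$. Hence
\[
\|e^{T\Delta}u_j\|_{L^2(\Omega)}\ge\tfrac12e^{-\lambda_j^2T},\qquad\|e^{t\Delta}u_j\|_{L^2((0,T)\times\omega)}\le C_Te^{-\lambda_j^3}.
\]
This contradicts the observability inequality, which is equivalent to null controllability.
\end{proof}

\end{document}
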